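\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\newtheorem{defn}[subsubsection]{Definition}
\numberwithin{equation}{section}

\newcommand{\nc}{\newcommand}
\nc{\ssec}{\subsection}
\nc{\sssec}{\subsubsection}
\nc{\on}{\operatorname}
\nc{\CY}{\mathcal Y}\nc{\CX}{\mathcal X}\nc{\CO}{\mathcal O}
\nc{\CC}{\mathcal C}\nc{\CG}{\mathcal G}
\nc{\BZ}{\mathbb Z}\nc{\BQ}{\mathbb Q}\nc{\BG}{\mathbb G}\nc{\BF}{\mathbb F}
\nc{\bC}{\mathbf C}\nc{\bD}{\mathbf D}\nc{\bR}{\mathbf R}
\nc{\fa}{\mathfrak a}\nc{\fb}{\mathfrak b}\nc{\one}{\mathbf 1}
\nc{\QCoh}{\on{QCoh}}\nc{\ShvCat}{\on{ShvCat}}\nc{\Spec}{\on{Spec}}
\nc{\Tot}{\on{Tot}}\nc{\fib}{\on{fib}}\nc{\Bun}{\on{Bun}}
\nc{\uHom}{\underline{\on{Hom}}}
\nc{\bLoc}{\mathbf{Loc}}\nc{\bGamma}{\mathbf\Gamma}
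\nc{\Genh}{\bGamma^{\on{enh}}}
\nc{\mmod}{\text{-}\mathbf{mod}}
\nc{\cl}{{}^{cl}}\nc{\hO}{\widehat\CO}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title{Which algebraic stacks are 1-affine?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a necessary and sufficient condition for a quasi-separated spectral algebraic stack to be 1-affine, with no assumption of quasi-compactness, finiteness or characteristic. In characteristic $0$ the condition is that the stabilizers be affine and the stack be \emph{adically taut}. For a locally Noetherian stack, the latter means that its irreducible components are quasi-compact.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

\ssec{The problem}

\sssec{}
To a prestack $\CY$, Gaitsgory \cite{Ga} attaches the $\infty$-category $\ShvCat(\CY)$ of sheaves of categories on it, and an adjunction
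$$\bLoc_\CY:\QCoh(\CY)\mmod\rightleftarrows\ShvCat(\CY):\Genh_\CY.$$
He calls $\CY$ \emph{1-affine} if this adjunction is an equivalence. His main theorem \cite[Theorem 2.2.6]{Ga} says that an algebraic stack over a field of characteristic $0$ is 1-affine if it is quasi-compact, eventually coconnective, locally almost of finite type, and has affine diagonal.

\sssec{}
The strongest later result that we know of is due to Stefanich \cite[Theorem 1.0.7]{St}. For a Noetherian spectral algebraic stack with separated and 0-affine diagonal, he shows that the following are equivalent:
\begin{itemize}
\item the stack is 1-affine;
\item products in $\QCoh$ have bounded cohomological amplitude;
\item the stack is \emph{well stabilized}, i.e., no stabilizer at a geometric point of positive characteristic contains $\BG_a$.
\end{itemize}
This removes eventual coconnectivity, as Gaitsgory had conjectured. Stefanich also relaxes the Noetherian and separation hypotheses in several cases, and suggests that they can always be dropped.

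\sssec{}
These theorems concern quasi-compact stacks, so they do not apply to $\Bun_G$, or even to all separated schemes. Yet quasi-compactness is not necessary: an infinite disjoint union of points is 1-affine. Our aim is to determine all 1-affine algebraic stacks.

\ssec{Main results}

\sssec{}
We prove (Theorem \ref{t:main}) that an algebraic stack is 1-affine \emph{if and only if} its stabilizers are affine, its quasi-compact opens have bounded products, and it is adically taut. The first condition governs $\Genh$, and the other two govern $\bLoc$. This answers parts (2) and (4) of \cite[Question 1.3.3]{Ga} for all algebraic stacks.

In characteristic $0$ the second condition follows from the first. For stacks with separated diagonal we make it explicit in all characteristics (Theorem \ref{t:sep}). Of the two equivalences above, the one with bounded products thus holds for every quasi-compact stack with affine stabilizers. The one with well stabilization fails if either the Noetherian or the separation hypothesis is dropped (Sect.~\ref{ss:examples}).

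\sssec{}
Adic tautness is the replacement for quasi-compactness. It asks that each quasi-compact open avoid the formal completion of the stack along the complement of some larger one. It fails for $\Bun_G$, with $G$ reductive, unless $G$ is a torus. Outside the locally Noetherian case it is not a topological condition.

\sssec{}
Our method also reaches groups that are not of finite type (Theorem \ref{t:BG}). In characteristic $0$, the classifying prestack of an affine group scheme is 1-affine exactly when the group has finite cohomological dimension. We also disprove \cite[Conjecture 2.5.9]{Ga}, on derived groups.

\sssec{Methods}
We show that full faithfulness of $\bLoc$ is detected by the vanishing of one section of one sheaf (Theorem \ref{t:crit}). This condition is a weakening of Mathew's descendability \cite{Ma}. It takes the place of the monadicity and codescent criteria of \cite[Sect. 6]{Ga} and \cite[Sect. 3.3]{St}.

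To verify it we bound $\on{Ext}$ out of flat sheaves. This idea is used in \cite[Sect. 8.3]{Ga}, and by Hall \cite{Ha} and Jiang \cite{Ji} to prove descendability for stacks of finite cohomological dimension. The word ``taut'' is borrowed from Huber \cite{Hu}, who uses it for spaces in which quasi-compact opens have quasi-compact closures.

\ssec{Organization of the paper}
Part I states the results and proves two general criteria. Part II proves the main theorem and makes its conditions explicit. Part III treats classifying prestacks.

\ssec{Conventions}

\sssec{}
Affine schemes are spectra of connective $E_\infty$-rings, prestacks are accessible, and module categories are presentable and stable. Over a field of characteristic $0$ this is the setting of \cite{Ga}. Gradings are cohomological.

A \emph{space} is a quasi-compact quasi-separated spectral algebraic space. A map of prestacks is \emph{representable} if its base change to any affine scheme is a space. An \emph{fppf} map is one that is faithfully flat, and finitely presented on classical truncations. A \emph{cover} of a prestack $\CY$ is a map $U\to\CY$, with $U$ affine, to which every map from an affine scheme lifts fppf-locally.

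\sssec{}
An \emph{algebraic stack} is an fppf sheaf with representable diagonal which is a union of opens admitting an fppf map from an affine scheme. Such a map is called an \emph{atlas}; it is a cover. Thus, as in \cite[Sect. 2.2]{Ga}, quasi-separatedness is part of the definition, and we claim nothing without it.

The \emph{stabilizers} are the classical automorphism groups of field-valued points. We write $\cl\CY$ for the classical truncation. The t-structure on $\QCoh(\CY)$ is left and right complete, with the same heart as for $\cl\CY$.

\sssec{}
We use freely that spaces are 1-affine \cite[Theorem 10.2.0.2]{Lu2}, and that sheaves of categories and their sections satisfy fppf descent \cite[Sect. D.3]{Lu2}. Given these facts, the formal results of \cite[Sects. 3, 5.4 and B.1]{Ga} hold in our setting with the same proofs. In particular, let $g:\CY'\to\CY$ be representable and $\CC\in\ShvCat(\CY)$. Then $g^*:\bGamma(\CY,\CC)\to\bGamma(\CY',\CC)$ has a continuous right adjoint $g_*$ satisfying base change, and $g_*g^*\simeq g_*\CO\otimes-$.

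\bigskip
\centerline{\bf Part I: Generalities}

\section{Statements of the results}

\ssec{Two conditions}

\begin{defn}
A quasi-compact algebraic stack $\CX$ has \emph{bounded products} if there is $d$ such that every countable product of objects of $\QCoh(\CX)^{\le0}$ lies in $\QCoh(\CX)^{\le d}$.
\end{defn}

\sssec{}
Let $V,V'$ be quasi-compact opens of an algebraic stack $\CY$. For an ordinary ring $B$ and a map $\Spec B\to\CY$, choose finitely generated ideals $\fb$ and $\fa$ cutting out the complements of the preimages of $V$ and $V'$, respectively. We write $V\ll V'$ if, for every such map,
\begin{equation}\label{e:ll}
\fb^N\subset\bigcap_{n\ge1}\fa^n\quad\text{for some }N.
\end{equation}
The choice of ideals does not matter, and the relation persists when $V'$ is enlarged. Condition \eqref{e:ll} ascends along ring maps and descends along faithfully flat ones. So it can be tested on atlases of the quasi-compact opens of $\cl\CY$.

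\begin{defn}
$\CY$ is \emph{adically taut} if for every quasi-compact open $V$ there is a quasi-compact open $V'$ with $V\ll V'$.
\end{defn}

A quasi-compact stack is adically taut: take $V'=\CY$.

\ssec{The classification}

\begin{thm}\label{t:main}
Let $\CY$ be any algebraic stack.

\noindent{\em(a)} $\Genh_\CY$ is fully faithful if and only if the stabilizers of $\CY$ are affine.

\noindent{\em(b)} $\bLoc_\CY$ is fully faithful if and only if $\CY$ is adically taut and every quasi-compact open of $\cl\CY$ has bounded products.

Hence $\CY$ is 1-affine if and only if these three conditions hold. In particular, $\CY$ is 1-affine if and only if $\cl\CY$ is.
\end{thm}

Point (a) is proved in Sect.~\ref{s:Gamma} and point (b) in Sects.~\ref{s:qc} and \ref{s:nonqc}. The next four statements are deduced in Sect.~\ref{s:explicit}.

\begin{thm}\label{t:char0}
An algebraic stack over $\BQ$ is 1-affine if and only if it has affine stabilizers and is adically taut.
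\end{thm}

\begin{thm}\label{t:sep}
An algebraic stack $\CY$ with separated diagonal is 1-affine if and only if:

\noindent{\em(i)} it has affine stabilizers and is well stabilized;

\noindent{\em(ii)} for every quasi-compact open $V\subset\cl\CY$ there is an integer $N\ge1$ such that $V[1/N]$ has finite cohomological dimension;

\noindent{\em(iii)} it is adically taut.
\end{thm}

\begin{cor}\label{c:noeth}
Let $\cl\CY$ be locally Noetherian. Assume that $\CY$ lies over $\BQ$ or has separated diagonal. Then $\CY$ is 1-affine if and only if it has affine stabilizers, is well stabilized, and all its irreducible components are quasi-compact.
\end{cor}

\begin{cor}\label{c:Bun}
Let $G$ be a connected reductive group over an algebraically closed field. The stack $\Bun_G$ of a smooth connected projective curve is 1-affine if and only if $G$ is a torus.
\end{cor}

When the diagonal is not separated and positive characteristics occur, we do not give a geometric translation of bounded products. Sect.~\ref{sss:nonsep} shows that no condition on stabilizers can provide one.

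\ssec{Classifying prestacks}
The following is proved in Sect.~\ref{s:BG}.

\begin{thm}\label{t:BG}
Let $k$ be a field of characteristic $0$.

\noindent{\em(a)} Let $G$ be any classical affine group scheme over $k$. Then $BG$ is 1-affine if and only if there is $d$ such that $H^i(G,M)=0$ for all $i>d$ and all representations $M$.

\noindent{\em(b)} There is a commutative affine DG group scheme $\CG$, almost of finite type over $k$, such that $B\CG$ is not 1-affine.
\end{thm}

\section{A criterion for full faithfulness of $\bLoc$}

\ssec{Universally null systems}

\sssec{}
Let $\bR$ be a presentably symmetric monoidal stable category. An \emph{ideal} is a full stable subcategory closed under colimits and under tensoring with all objects. For an $\bR$-module $\bC$ and $F\in\bR$, let $\uHom(F,-):\bC\to\bC$ be right adjoint to $F\otimes-$. For fixed $c\in\bC$, the objects $F$ with $\uHom(F,c)=0$ form an ideal. Put $F^\vee=\uHom(F,\one)\in\bR$.

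A cofiltered system of maps $F_\alpha\to\one$ is \emph{universally null} if $\lim_\alpha(F_\alpha\otimes c)=0$ for every object $c$ of every $\bR$-module.

\begin{lem}\label{l:null}
Let $\{F_\alpha\to\one\}$ be universally null. Then:

\noindent{\em(a)} the cones of the maps $F_\alpha\to\one$ generate the unit ideal;

\noindent{\em(b)} $\colim_\alpha F_\alpha^\vee=0$.
\end{lem}

\begin{proof}
(a) The quotient of $\bR$ by the ideal in question is an $\bR$-module in which every map $F_\alpha\otimes c\to c$ is invertible. So it is zero.

(b) We apply the hypothesis to a presentable substitute for $\bR^{\on{op}}$. Choose an uncountable regular $\kappa$, larger than the index category, such that $\bR=\on{Ind}_\kappa(\bR^\kappa)$, and such that the category $\bR^\kappa$ of $\kappa$-compact objects contains $\one$ and the $F_\alpha$ and is closed under $\otimes$.

Let $\bD\subset\bR$ be the closure of $\one$ under $\kappa$-small limits, $\kappa$-small colimits, and the functors $\uHom(F,-)$ for $F\in\bR^\kappa$. It is stable and essentially small. The rule $(F,c)\mapsto\uHom(F,c)$ is an action of $\bR^\kappa$ on $\bD^{\on{op}}$ which preserves $\kappa$-small colimits in each variable. Hence $\on{Ind}_\kappa(\bD^{\on{op}})$ is an $\bR$-module, and the Yoneda embedding $y$ of $\bD^{\on{op}}$ into it is $\bR^\kappa$-linear \cite[Sect. 4.8.1]{Lu1}. Since $y$ preserves limits,
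$$y(\colim_\alpha F_\alpha^\vee)\simeq\lim_\alpha\big(F_\alpha\otimes y(\one)\big)=0.$$
As $y$ is fully faithful, the claim follows.
\end{proof}

\ssec{Internal descendability}

\sssec{}\label{sss:notation}
Let $\CY$ be a prestack with representable diagonal, $f:U\to\CY$ a cover, and $\bR=\QCoh(\CY)$. Put
$$A=f_*\CO_U,\qquad I=\fib(\CO\to A),\qquad I^n=I^{\otimes n}.$$
Let $\epsilon_n:I^n\to\CO$ be the natural map and $e_n:\CO\to(I^n)^\vee$ its dual. The cone $Q_n$ of $\epsilon_n$ has a filtration with quotients $A\otimes I^k=f_*f^*I^k$, for $0\le k<n$.

The cover is \emph{descendable} \cite{Ma} if $\epsilon_n=0$, or equivalently $e_n=0$, for some $n$. We call it \emph{internally descendable} if $f^*(e_n)=0$ for some $n$. Although $f^*(\epsilon_1)$ always vanishes, this is a real condition, since $f^*$ need not commute with duals.

\begin{thm}\label{t:crit}
The following are equivalent:

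\noindent{\em(a)} $\bLoc_\CY$ is fully faithful;

\noindent{\em(b)} the system $\{I^n\to\CO\}$ is universally null;

\noindent{\em(c)} $f$ is internally descendable.
\end{thm}

\sssec{Proof that (a) and (b) are equivalent}\label{sss:ab}
Let $U^\bullet$ be the \v Cech nerve of $f$. Its terms are spaces, hence 1-affine. So for an $\bR$-module $\bC$ the unit of the adjunction is
$$\eta:\bC\to\bGamma(\CY,\bLoc_\CY\bC)\simeq\Tot\big(\QCoh(U^\bullet)\otimes_\bR\bC\big).$$
The right adjoint of $\eta$ sends $\eta(c)$ to $\Tot(A^{\otimes(\bullet+1)}\otimes c)$. The tower of partial totalizations of $A^{\otimes(\bullet+1)}$ is $\{Q_n\}$ \cite[Proposition 2.14]{MNN}. Hence (b) says precisely that $\eta$ is fully faithful for every $\bC$.

It remains to see that (b) makes $\eta$ essentially surjective. By Lemma \ref{l:null}(a), $A$ generates the unit ideal. So the target of $\eta$ is generated under colimits by the objects $A\otimes x=f_*f^*x$. As $U$ is affine, $\QCoh(U)\otimes_\bR\bC$ is generated by the objects $f^*\eta(c)$. Finally, $f_*f^*\eta(c)=\eta(A\otimes c)$.

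\sssec{Proof that (b) implies (c)}
By Lemma \ref{l:null}(b) we have $\colim_nH^0(U,f^*(I^n)^\vee)=0$. So the image $f^*(e_n)$ of $1\in H^0(U,\CO_U)$ vanishes for some $n$.

\sssec{Proof that (c) implies (b)}\label{sss:cb}
Suppose $f^*(e_n)=0$. Put $D=(I^n)^\vee$, and let $\nu:Q_n^\vee\to\CO$ be the fiber of $e_n$. Then $f^*\nu$ has a section, and hence so does $A\otimes\nu=f_*f^*\nu$. Moreover $\nu\otimes\epsilon_n=0$, since this map is adjoint to $e_n\circ\nu$.

We first show that $A$ generates the unit ideal. The colimit of $\CO\to D\to D^{\otimes2}\to\cdots$ vanishes, as one checks after applying $f^*$. So $\CO=\colim_m\fib(\CO\to D^{\otimes m})$ lies in the ideal generated by $Q_n^\vee$. This last object is a finite extension of the $A$-modules $(A\otimes I^k)^\vee$, and any $A$-module $M$ is a retract of $A\otimes M$.

Now let $c$ be an object of an $\bR$-module, and consider
$$\uHom(A,I^n\otimes c)\to\uHom(A,c)\to\uHom(A\otimes Q_n^\vee,c).$$
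The composite is obtained by applying $\uHom(A,-)$ to the adjoint of $\nu\otimes\epsilon_n\otimes\on{id}_c$, so it is zero. The second arrow has a retraction, because $A\otimes\nu$ has a section. Hence the first arrow is zero.

Replacing $c$ by $I^m\otimes c$, we find that the tower $\{\uHom(A,I^m\otimes c)\}_m$ is pro-zero. Therefore $\uHom(A,-)$ kills $\lim_m(I^m\otimes c)$. Since $A$ generates the unit ideal, this limit vanishes. \qed

\ssec{Computing on the cover}

\begin{lem}\label{l:retract}
Suppose $f^*(e_n)=0$, and let $E_i,M_i$ be families of objects of $\QCoh(\CY)$. Then $f^*\prod_i\uHom(E_i,M_i)$ is a retract of an object having a filtration with quotients
$$f^*f_*\prod_i\uHom_U\big(f^*E_i,\,f^*(I^k\otimes M_i)\big),\qquad 0\le k<n.$$
\end{lem}

\begin{proof}
Put $\Phi(F)=\prod_i\uHom(E_i,F\otimes M_i)$. The composite of the natural maps
$$Q_n^\vee\otimes\Phi(\CO)\to Q_n^\vee\otimes\Phi(Q_n)\to\Phi(Q_n^\vee\otimes Q_n)\to\Phi(\CO)$$
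is $\nu\otimes\on{id}$, with $\nu$ as in Sect.~\ref{sss:cb}. A section of $f^*\nu$ therefore yields a retraction of $f^*\Phi(\CO)\to f^*\Phi(Q_n)$. Now apply $f^*\Phi$ to the filtration of $Q_n$.
\end{proof}

\section{Full faithfulness of $\Genh$}\label{s:Gamma}

\ssec{Spaces with affine fibers}

\begin{lem}\label{l:fibers}
Let $W\to\Spec B$ be a map from a space to an affine scheme, whose classical fibers are affine. Then $\CO_W$ generates $\QCoh(W)$.
\end{lem}

\begin{proof}
If a cofiltered limit of classical spaces along affine maps is affine, then so is some term \cite[Theorem C]{Ry1}. Each residue field of $H^0B$ is a filtered colimit of rings $H^0B[1/s]/(s_1,\dots,s_r)$. So each point lies in the spectrum of such a ring over which $\cl W$ becomes affine.

The constructible topology is quasi-compact, so finitely many of these rings suffice. Let $t_1,\dots,t_m$ be all the elements that define them. Then for every $\sigma\subset\{1,\dots,m\}$, the locally closed subspace
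$$W_\sigma=\{t_i=0\text{ for }i\in\sigma,\ \ t_i\text{ invertible for }i\notin\sigma\}\subset\cl W$$
is affine (possibly empty).

Let $0\ne F\in\QCoh(W)$; we must show $\Gamma(W,F)\neq0$. For any $t$, one of $F[1/t]$ and $\on{Cone}(t:F\to F)$ is non-zero. Hence there is $\sigma$ with $F\otimes_BK_\sigma\ne0$, where
$$K_\sigma=\bigotimes_{i\in\sigma}\on{Cone}(t_i:B\to B)\otimes\bigotimes_{i\notin\sigma}B[1/t_i].$$
View $F\otimes_BK_\sigma$ as an object on the open where the $t_i$, $i\notin\sigma$, are invertible. Its cohomology sheaves are killed by $t_i^2$ for $i\in\sigma$, so they are finite extensions of sheaves on $W_\sigma$. Thus they have no higher cohomology, and the non-zero ones have non-zero sections. By left completeness,
$$\Gamma(W,F)\otimes_BK_\sigma\simeq\Gamma(W,F\otimes_BK_\sigma)\neq0.\qedhere$$
\end{proof}

\ssec{Proof of Theorem \ref{t:main}(a)}

\sssec{Sufficiency}\label{sss:suff}
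This part applies to any prestack $\CY$ with representable diagonal and affine stabilizers. Let $\CC\in\ShvCat(\CY)$, and let $g:S\to\CY$ be a map with $S$ affine. We must show that
\begin{equation}\label{e:counit}
\QCoh(S)\otimes_{\QCoh(\CY)}\bGamma(\CY,\CC)\to\bGamma(S,\CC)
\end{equation}
is an equivalence.

Put $W=S\times_\CY S$, with projections $p_1,p_2$. The classical fibers of $W\to S\times S$ are empty or torsors under stabilizers, so Lemma \ref{l:fibers} applies. Hence the image of $p_2^*$ generates
$$\bGamma(W,\CC)\simeq\QCoh(W)\otimes_{\QCoh(S)}\bGamma(S,\CC),$$
that is, $p_{2*}$ is conservative. So is $p_1^*$, since $p_1$ has a section. As $g^*g_*\simeq p_{2*}p_1^*$, the functor $g_*:\bGamma(S,\CC)\to\bGamma(\CY,\CC)$ is conservative.

Taking for $\CC$ the unit sheaf of categories, we see that $g^*\QCoh(\CY)$ generates $\QCoh(S)$. Thus the functors from $\bGamma(\CY,\CC)$ to the two sides of \eqref{e:counit} both have continuous conservative right adjoints. By the Barr--Beck--Lurie theorem, both sides are monadic over $\bGamma(\CY,\CC)$. The functor \eqref{e:counit} induces an isomorphism of the monads, each being $g_*\CO_S\otimes-$. So it is an equivalence.

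\sssec{Necessity}
Let $\Genh_\CY$ be fully faithful, and let $S=\Spec K\to\CY$ be a geometric point with stabilizer $G$. By \cite[Proposition 3.1.9]{Ga},
$$\QCoh(S\times_\CY S)\simeq\QCoh(S)\otimes_{\QCoh(\CY)}\QCoh(S),$$
so this category is generated by the structure sheaf. The same then holds for any closed subgroup $H\subset G$, because $H\to S\times_\CY S$ is affine.

If $G$ is not affine, we can take $H$ smooth, connected and non-trivial with $H^0(H,\CO)=K$ \cite[III.3.8]{DG}. Put $B=\Gamma(H,\CO)$, so that $\QCoh(H)$ is the symmetric monoidal category of $B$-modules. Skyscrapers at two distinct points give non-zero $B$-modules $M,M'$ in degree $0$ with $M\otimes_BM'=0$. This is impossible. Indeed, if $H^{<0}B=0$ and $H^0B=K$, the map $H^0M\otimes_KH^0M'\to H^0(M\otimes_BM')$ is injective for modules in degrees $\ge0$ \cite[Sect. 4.1]{Lu3}. \qed

\bigskip
\centerline{\bf Part II: Algebraic Stacks}

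\section{The quasi-compact case}\label{s:qc}

In this section $\CX$ is a quasi-compact algebraic stack with an atlas $f:U\to\CX$. We keep the notation of Sect.~\ref{sss:notation}. Since $f$ is representable, $f_*$ has finite cohomological amplitude, and $I$ is bounded above.

\ssec{A key lemma}

\begin{lem}\label{l:tower}
Let $\CX$ be classical, $M\in\QCoh(\CX)^\heartsuit$ and $n\geq1$. Then $\uHom(I^n,M)$ is the limit of a tower of bounded objects of $\QCoh(\CX)^{\le-n}$.
\end{lem}

\sssec{Step 1}
By Rydh's approximation theorem \cite{Ry2}, $\CX$ is a cofiltered limit, along affine maps, of stacks of finite presentation over $\BZ$. The atlas descends to one of them \cite[Theorem C and Appendix B]{Ry1}. So $f$ is the base change, along a map $h:\CX\to\CX_0$, of an atlas $f_0:U_0\to\CX_0$ of such a stack.

Let $I_0$ be the analogue of $I$ for $f_0$, and put $E=I_0^n$, so that $h^*E=I^n$. The projection $p:U_0\times_{\CX_0}U_0\to U_0$ is faithfully flat. Hence for $L\in\QCoh(U_0)^\heartsuit$ the object
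$$f_0^*I_0\otimes L\simeq\fib(L\to p_*p^*L)$$
lies in degrees $\ge1$. It follows that $f_0^*E$ is represented by a complex of flat modules in degrees $[n,b]$, for some $b$. Its cohomology groups are countable.

\sssec{Step 2}
Coherent complexes on $\CX_0$ or $U_0$ are compact in each category $\QCoh^{\ge a}$ that contains them. In particular, a map in $\QCoh^{\ge a}$ between filtered colimits of coherent complexes is a filtered colimit of maps between their terms. We use this in two inductions on the length of a complex.

First, every quasi-coherent sheaf on $\CX_0$ is a filtered colimit of coherent ones \cite[Proposition 15.4]{LMB}. Writing $E$ as the cone of $H^b(E)[-b-1]\to\tau^{<b}E$, we find inductively that $E$ is a filtered colimit of coherent complexes in degrees $[n,b]$. By countability we can extract a sequence with $E=\colim_kE_k$.

Second, the stupid filtration and Lazard's theorem show that $f_0^*E$ is a filtered colimit of complexes of finite free modules in degrees $[n,b]$. Compare the two presentations of $f_0^*E$ using compactness. We find that for each $k$ and all large $k'$, the map $f_0^*E_k\to f_0^*E_{k'}$ factors through a complex of finite free modules in degrees $[n,b]$.

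\sssec{Step 3}
Put $T_k=\uHom(h^*E_k,M)\in\QCoh(\CX)^{\ge-b}$, so that $\uHom(I^n,M)=\lim_kT_k$. Since $h^*E_k$ is almost perfect and $M$ is bounded below, the formation of $T_k$ commutes with the flat pullback $f^*$. By Step 2, the tower $\{H^j(T_k)\}_k$ is therefore pro-zero for each $j>-n$.

Pro-zero towers are closed under extensions. So for every $m>-n$,
$$\lim_k\tau^{>-n}T_k\simeq\lim_k\tau^{>m}T_k\in\QCoh(\CX)^{>m}.$$
Hence this limit vanishes, and $\uHom(I^n,M)=\lim_k\tau^{\le-n}T_k$. \qed

\ssec{Bounded products}

\begin{prop}\label{p:qc}
The following are equivalent:

\noindent{\em(a)} $\bLoc_\CX$ is fully faithful, i.e., $f$ is internally descendable;

\noindent{\em(b)} $\CX$ has bounded products;

\noindent{\em(c)} $\cl\CX$ has bounded products.

Moreover, $f$ is descendable if and only if $\cl\CX$ has finite cohomological dimension. In that case {\em(a)--(c)} hold.
\end{prop}

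\begin{proof}
Assume (a), and apply Lemma \ref{l:retract} with $E_i=\CO$. Products in $\QCoh(U)$ are t-exact, $I$ is bounded above, and $f_*$ has finite amplitude. This gives (b). Direct image along $\iota:\cl\CX\to\CX$ is t-exact, conservative and preserves products, so (b) implies (c).

Assume (c), with constant $d$. We have
\begin{equation}\label{e:Post}
(I^n)^\vee=\lim_k\uHom(I^n,\tau^{\ge-k}\CO),
\end{equation}
and the $k$-th fiber of this tower is $\iota_*\uHom(\iota^*I^n,H^{-k}\CO)[k]$. The limit of a tower is the fiber of a map between two countable products. So, by Lemma \ref{l:tower}, the $k$-th fiber lies in degrees $\le d+1-n-k$. The tower \eqref{e:Post} thus stabilizes in each range of degrees, and left completeness gives $(I^n)^\vee\in\QCoh(\CX)^{\le d+1-n}$. Hence $f^*(e_{d+2})=0$.

Suppose that $\cl\CX$ has cohomological dimension $\le d$. The same argument, carried out after applying $\Gamma(\CX,-)$, puts $\Gamma(\CX,(I^n)^\vee)$ in degrees $\le d+1-n$. So $e_{d+2}=0$.

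Conversely, let $\epsilon_n=0$. Then each $M\in\QCoh(\CX)^\heartsuit$ is a retract of $Q_n\otimes M$. The complex $\Gamma(\CX,Q_n\otimes M)$ is an extension of the complexes $\Gamma(U,f^*(I^k\otimes M))$ with $k<n$, which are bounded above independently of $M$.
\end{proof}

\section{The general case: proof of Theorem \ref{t:main}(b)}\label{s:nonqc}

Let $\CY$ be an algebraic stack and $\bR=\QCoh(\CY)$. The letters $V,W$, with or without decorations, denote quasi-compact opens. The embedding $j_V:V\to\CY$ is representable. Put
$$A_V=j_{V*}\CO_V,\qquad P_V=\fib(\CO\to A_V),\qquad \hO_V=P_V^\vee.$$
Thus $\hO_V$ is the completion of $\CO$ along the \emph{complement} of $V$. Theorem \ref{t:main}(b) follows by combining Propositions \ref{p:qc}, \ref{p:opens}, \ref{p:compl} and \ref{p:taut}.

\ssec{Reduction steps}

\begin{prop}\label{p:opens}
$\bLoc_\CY$ is fully faithful if and only if every $\bLoc_V$ is fully faithful and the system $\{P_V\to\CO\}$ is universally null.
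\end{prop}

\begin{proof}
Let $\bC$ be a $\QCoh(V)$-module. By \cite[Propositions 3.2.6(a,i) and B.1.3]{Ga}, $\bLoc_\CY\bC$ is the direct image of $\bLoc_V\bC$. So the unit maps of $\bC$ for $\CY$ and for $V$ agree, and full faithfulness passes from $\CY$ to $V$.

Assume from now on that every $\bLoc_V$ is fully faithful. Since $\CY=\colim V$ as a prestack, the unit map of an $\bR$-module $\bC$ is
$$\eta:\bC\to\lim_V\big(\QCoh(V)\otimes_\bR\bC\big).$$
Its right adjoint sends $\eta(c)$ to $\lim_V(A_V\otimes c)$. Hence $\eta$ is fully faithful for all $\bC$ if and only if $\{P_V\}$ is universally null. In that case the $A_V$ generate the unit ideal, by Lemma \ref{l:null}(a). As $\bC\to\QCoh(V)\otimes_\bR\bC$ is essentially surjective, the argument of Sect.~\ref{sss:ab} shows that $\eta$ is essentially surjective too.
\end{proof}

\begin{prop}\label{p:compl}
The system $\{P_V\to\CO\}$ is universally null if and only if
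\begin{equation}\label{e:star}
\text{for every $V$ there is $V'$ such that }\hO_{V'}|_V=0.
\end{equation}
\end{prop}

\begin{proof}
Since $\uHom(P_{V'},A_{V'})=0$, we have $\hO_{V'}=\uHom(P_{V'},P_{V'})$. This is an algebra acting on $P_{V'}$, and its unit $\CO\to\hO_{V'}$ has fiber $A_{V'}^\vee$. The algebra vanishes on $V$ if and only if its unit vanishes on an atlas of $V$. This property persists when $V'$ grows, and \eqref{e:star} is equivalent to $\colim_{V'}\hO_{V'}=0$. So Lemma \ref{l:null}(b) gives the ``only if'' direction.

Assume \eqref{e:star}. Then $\CO=\colim_VA_V^\vee$, and $A_V^\vee$ is an $A_V$-module, so the $A_V$ generate the unit ideal. Let $c$ be an object of an $\bR$-module. Being a module over $\hO_{V'}$, the object $P_{V'}\otimes c$ is a retract of $\uHom(\hO_{V'},P_{V'}\otimes c)$. For fixed $V$ and large $V'$ we have $A_V\otimes\hO_{V'}=0$, and hence $\uHom(A_V,P_{V'}\otimes c)=0$. So $\lim_{V'}(P_{V'}\otimes c)$ is killed by every $\uHom(A_V,-)$, and it vanishes.
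\end{proof}

\ssec{Completions and adic tautness}

\begin{prop}\label{p:taut}
Condition \eqref{e:star} implies that $\CY$ is adically taut. The converse holds if every $\bLoc_W$ is fully faithful.
\end{prop}

\sssec{Proof of the first assertion}
Suppose $\hO_{V'}|_V=0$. Let $g:\Spec B\to\CY$, $\fa$ and $\fb$ be as in \eqref{e:ll}, and put $\widehat B=\lim_nB/\fa^n$. Any $A_{V'}$-module pulls back to zero on $\Spec B/\fa^n$. So there are no non-zero maps, of any degree, from $A_{V'}^\vee$ to $g_*\widehat B$.

Hence $\CO\to g_*\widehat B$ factors through $\hO_{V'}$, and the map of $B$-modules $B\to\widehat B$ factors through $g^*\hO_{V'}$. The latter vanishes after inverting any $s\in\fb$. Therefore each $s\in\fb$ is nilpotent in $\widehat B$, which gives \eqref{e:ll}.

\sssec{Proof of the converse, Step 1}
Let $V\ll V'$, and let $S=\Spec B$ be any affine scheme over $\CY$. Let $\fb$ and $\fa=(a_1,\dots,a_r)$ be the corresponding ideals of $H^0B$. We claim that each $s\in\fb$ acts nilpotently on the object $P_{V'}|_S$.

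Choose a power $t$ of $s$ lying in $\bigcap_n\fa^n$. We have
$$P_{V'}|_S=\colim_mK_m,\qquad K_m=\bigotimes_{i=1}^r\fib(a_i^m:B\to B).$$
Each $a_i^{2m}$ acts by zero on $K_m$. Hence so does $t\in(a_1^{2m},\dots,a_r^{2m})$. The colimit is the cone of an endomorphism of $\bigoplus_mK_m$, so $t^2$ acts on it by zero.

\sssec{Step 2}
Let $V\ll V'$, let $W$ be arbitrary, and let $E,M\in\QCoh(W)$. We claim that if $E$ or $M$ equals $P_{V'}|_W$, then $\uHom_W(E,M)$ vanishes on $V\cap W$.

Let $f:U\to W$ be an atlas; it is internally descendable by Theorem \ref{t:crit}. By Step 1 for $S=U$, each $s\in\fb$ acts nilpotently on $\uHom_U(f^*E,f^*(I^k\otimes M))$. So this object vanishes over $V$, and by base change so does its direct image. The claim now follows from Lemma \ref{l:retract}.

\sssec{Step 3}
Let $V\ll V'$. We have $\CO=\lim_WA_W$, and so
$$\hO_{V'}=\lim_WT_W,\qquad T_W=j_{W*}\uHom_W(P_{V'}|_W,\CO_W).$$
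By Step 2, each $T_W$ vanishes on $V$. It remains to see that this limit commutes with restriction, and here we use adic tautness a second time.

For $W\subset W'$, the fiber of $T_{W'}\to T_W$ is
$$j_{W'*}\uHom_{W'}(P_{V'}|_{W'},P_W|_{W'}).$$
By Step 2, it vanishes on every $V_1$ with $V_1\ll W$. Since $\CY$ is adically taut, the system $\{T_W|_{V_1}\}_W$ is eventually constant for each $V_1$. Its limit is thus preserved by restriction to smaller opens. So the limit in $\QCoh(\CY)=\lim_{V_1}\QCoh(V_1)$ is computed termwise, and $\hO_{V'}|_V=0$. \qed

\section{Explicit forms of the conditions}\label{s:explicit}

\ssec{Proof of Theorem \ref{t:char0}}
By Hall and Rydh \cite[Theorem 2.1]{HR}, a classical quasi-compact quasi-separated stack over $\BQ$ with affine stabilizers has finite cohomological dimension. By Proposition \ref{p:qc} it has bounded products. Now apply Theorem \ref{t:main}. \qed

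\ssec{Proof of Theorem \ref{t:sep}}

\sssec{}\label{sss:St}
By Theorem \ref{t:main}, it suffices to treat a classical quasi-compact stack $\CX$ with affine stabilizers and separated diagonal. We will reduce to the following theorem of Stefanich \cite[Theorem 1.0.2]{St}: \emph{if such a stack is Noetherian, it is 1-affine if and only if it is well stabilized.}

\sssec{Necessity}\label{sss:power}
Let $\CX$ be 1-affine. A subgroup $\BG_a$ of the stabilizer of a $K$-point gives a representable map $B\BG_{a,K}\to\CX$. Then $B\BG_{a,K}$ is 1-affine by \cite[Corollary 3.2.7]{Ga}. By Sect.~\ref{sss:St}, $K$ has characteristic $0$.

Choose an atlas $f$ and $n$ with $f^*(e_n)=0$, and put $D=(I^n)^\vee$. The composite $\CO\to D\to A\otimes D$ is zero, so $e_n$ lifts to $I\otimes D$. Taking tensor powers, we factor $e_{nm}$ as
\begin{equation}\label{e:power}
\CO\to I^m\otimes D^{\otimes m}\xrightarrow{\epsilon_m\otimes\on{id}}D^{\otimes m}\to(I^{nm})^\vee.
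\end{equation}
By \cite[Theorem 2.1]{HR} and Proposition \ref{p:qc}, some $\epsilon_m$ vanishes on $\CX_\BQ$. Hence so does $e_{nm}$. As $(I^{nm})^\vee$ is bounded below, taking its global sections commutes with $-\otimes\BQ$. So $Ne_{nm}=0$ for some $N\ge1$. The atlas is then descendable over $\CX[1/N]$, which gives (ii).

\sssec{Sufficiency, Step 1}
Write $\CX=\lim\CX_\lambda$, with affine transition maps, where the $\CX_\lambda$ are of finite presentation over $\BZ$ and have separated diagonal and affine stabilizers. This is possible by \cite{Ry2}, \cite[Theorem C]{Ry1} and \cite[Theorem 2.8]{HR}.

Let $\CX_\lambda^\circ$ be the set of points whose geometric stabilizer contains no $\BG_a$; equivalently, it contains a torus of full dimension. We claim that $\CX_\lambda^\circ$ is open. If $x\in\CX_\lambda^\circ$, spreading out this torus shows that $\CX_\lambda^\circ$ contains a dense open of the closure of $x$. So it suffices to show stability under generization.

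Suppose this fails. Then there is a map from a discrete valuation ring to $\CX_\lambda$, with closed point in $\CX_\lambda^\circ$, whose automorphism group contains $\BG_a$ in its generic fiber. The closure $H$ of this $\BG_a$ is a flat separated commutative group. Its geometric special fiber is affine of dimension one and contains no $\BG_a$, so it contains $\BG_m$. For a prime $\ell$ invertible in the ring, multiplication by $\ell$ on $H$ is \'etale. So $H[\ell]$ is \'etale and separated, with trivial generic fiber and non-trivial special fiber. This is absurd.

\sssec{Step 2}
Assume (i) and (ii). The stabilizer of a geometric point of $\CX$ is the decreasing intersection of the stabilizers of its images in the $\CX_\lambda$, so it equals one of them. Hence the preimages of the $\CX_\lambda^\circ$ form an increasing family of opens covering all points of positive characteristic. One of them, say $\CX_1$, contains the quasi-compact locus $N=0$. Thus $\CX=\CX_1\cup\CX_2$ with $\CX_2=\CX[1/N]$.

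By Sect.~\ref{sss:St} and Proposition \ref{p:qc}, $\CX_\lambda^\circ$ has bounded products. So does $\CX_1$, which is affine over it. So do $\CX_2$ and $\CX_{12}=\CX_1\cap\CX_2$, which have finite cohomological dimension. Finally, every $M\in\QCoh(\CX)$ is the fiber of
$$j_{1*}j_1^*M\oplus j_{2*}j_2^*M\to j_{12*}j_{12}^*M,$$
and these direct images preserve products and have finite amplitude. So $\CX$ has bounded products, and is 1-affine. \qed

\ssec{Locally Noetherian stacks}

\begin{lem}\label{l:closure}
If $\overline V\subset V'$, then $V\ll V'$. The converse holds if $\cl\CY$ is locally Noetherian.
\end{lem}

\begin{proof}
Let $\overline V\subset V'$ and $s\in\fb$. The closure of $\Spec B[1/s]$ misses $\Spec B/\fa$. So $s^N(1-a)=0$ for some $N$ and some $a\in\fa$, and then $s^N=a^ns^N\in\fa^n$ for all $n$.

For the converse, let $\Spec B$ be an atlas of a quasi-compact open of $\cl\CY$. By Krull's intersection theorem and \eqref{e:ll}, $(1-a)\fb^N=0$ for some $a\in\fa$. So $\Spec B[1/(1-a)]$ is a neighborhood of $\Spec B/\fa$ whose image misses $V$. This image is open, so $\overline V\subset V'$.
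\end{proof}

\sssec{Proof of Corollary \ref{c:noeth}}
The closure of a quasi-compact open is the union of the finitely many irreducible components that meet it. So, by Lemma \ref{l:closure}, adic tautness means that all components are quasi-compact. Over $\BQ$ we conclude by Theorem \ref{t:char0}. In the other case we conclude by Theorem \ref{t:main} and Sect.~\ref{sss:St}. \qed

\sssec{Proof of Corollary \ref{c:Bun}}
The stack $\Bun_G$ is smooth with affine diagonal, so its irreducible components are its connected components. If $G$ is a torus, they are quasi-compact and the stabilizers are tori. Otherwise, the bundles induced from line bundles along a coroot lie in the neutral component. Their automorphism groups have unbounded dimension, so that component is not quasi-compact. \qed

\ssec{Three examples}\label{ss:examples}

\sssec{1-affineness of schemes is not topological}
For $\lambda\in\Lambda=\bigoplus_{i\ge1}\BZ$ define recursively
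$$u_j(\lambda)=\lambda_j+\big(u_1(\lambda)+\dots+u_{j-1}(\lambda)\big)^2.$$
Let $M'_n\subset\Lambda$ be given by $u_1,\dots,u_n\ge0$. By induction, $u_1,\dots,u_n$ are superadditive on $M'_n$, so it is a monoid. Let $M_n\supset M'_n$ consist of those $\lambda$ for which $(\lambda_1,\dots,\lambda_n)$ is lexicographically non-negative. All large multiples of an element of $M_n$ lie in $M'_n$.

Let $k$ be a field and $x_i\in k[\Lambda]$ the $i$-th variable. Then $k[M_n]=k[M_{n+1}][1/x_{n+1}]$, and likewise for $M'_n$. Put $V_n=\Spec k[M_n]$ and $V'_n=\Spec k[M'_n]$. We obtain a universal homeomorphism
$$Y=\bigcup_nV_n\to Y'=\bigcup_nV'_n$$
of integral separated schemes that are not quasi-compact.

On $V_m$ with $m\ge n+2$, the function $x_{n+1}$ is divisible by every power of $x_{n+2}$. So $V_n\ll V_{n+1}$, and $Y$ is 1-affine. On the other hand, division by $x_{n+1}$ lowers $u_{n+1}$ by one, so the domain $k[M'_{n+1}]$ is $x_{n+1}$-adically separated. Thus $V'_0\ll V'_n$ holds for no $n$, and $Y'$ is not 1-affine.

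\sssec{Condition (ii) of Theorem \ref{t:sep} is needed}
Let $\CX$ be the limit over $n$ of the stacks
$$B\BG_{a,\BZ[1/n!]}\ \sqcup\ \coprod_{p\le n}B\alpha_{p,\BF_p},$$
along the affine maps induced by $\alpha_p\subset\BG_a$. It is quasi-compact, has affine diagonal, and is well stabilized. Each $\CX[1/N]$ contains some $B\alpha_p$ as an open and closed substack, so has infinite cohomological dimension. Hence $\CX$ is not 1-affine.

\sssec{Separatedness of the diagonal is needed in Theorem \ref{t:sep}}\label{sss:nonsep}
Let $G$ be the constant group $\BZ/p$ over $\BF_p[t]$. Let $H$ be its \'etale quotient that is trivial over $t\ne0$ and equals $\BZ/p$ over $t=0$; as a scheme, $H$ is a line with $p$ origins. Then $BH$ is a smooth Deligne--Mumford stack of finite type over $\BF_p$.

The map $h:BG\to BH$ is an isomorphism modulo each $t^n$. So the product of the sheaves $\CO/t^n$ on $BH$ is $h_*\Pi$, where $\Pi=\prod_n\BF_p[t]/t^n$ carries the trivial action. Over $t\ne0$ this complex computes $H^*(\BZ/p,\Pi[1/t])$, which is non-zero in all degrees $\geq0$. So $BH$ does not have bounded products, and it is not 1-affine.

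\bigskip
\centerline{\bf Part III: Beyond Algebraic Stacks}

\section{Classifying prestacks: proof of Theorem \ref{t:BG}}\label{s:BG}

Let $\CG$ be an affine DG group scheme over $k$. Then $B\CG$ has affine diagonal, and $f:\Spec k\to B\CG$ is a cover, with $A=\CO(\CG)$ the regular representation. By Sect.~\ref{sss:suff} and Theorem \ref{t:crit}, $B\CG$ is 1-affine if and only if $f$ is internally descendable.

\ssec{Proof of point (a)}

\sssec{}
The category $\QCoh(BG)^+$ is the bounded below derived category of representations of $G$, and $I=(A/k)[-1]$. Suppose that $G$ has cohomological dimension $\le d$. Then $\on{Ext}^{d+1}(M,k)=H^{d+1}(G,M^*)=0$ for every finite-dimensional $M$. Representations are locally finite, so $k$ has injective dimension $\le d$. Hence $\epsilon_{d+1}\in\on{Ext}^{d+1}((A/k)^{\otimes(d+1)},k)$ vanishes, and $f$ is descendable.

\sssec{}
Conversely, let $f^*(e_n)=0$ and $D=(I^n)^\vee$, so that $\CO\to A\otimes D$ is zero. Write $A=\colim A_\lambda$, where $A_\lambda=\CO(G_\lambda)$ and $G_\lambda$ runs over the quotients of $G$ of finite type. Since $D$ is bounded below, $\CO\to A_\lambda\otimes D$ is zero for some $\lambda$. So $e_n$ lifts to $I_\lambda\otimes D$, where $I_\lambda=\fib(\CO\to A_\lambda)$.

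In characteristic $0$, the group $G_\lambda$ has finite cohomological dimension. So $I_\lambda^m\to\CO$ is zero for some $m$, by the previous paragraph. The factorization \eqref{e:power}, with $I_\lambda^m$ in place of $I^m$, gives $e_{nm}=0$. As in the last paragraph of the proof of Proposition \ref{p:qc}, $G$ then has finite cohomological dimension. \qed

\ssec{Proof of point (b)}

\sssec{}
We use a graded version of the example in \cite[Sect. 7.3]{Ga}. Let $A=k[x_1,x_2,\dots]$, with zero differential and $x_i$ primitive of degree $-2i$. Put $\CG=\Spec A$. Each cohomology group of $A$ is finite-dimensional, so $\CG$ is almost of finite type.

The graded dual of $A$ is the polynomial algebra $R=k[y_1,y_2,\dots]$, with $y_i$ acting on $A$ by $\partial/\partial x_i$. The complex of maps from $A$ to $\CO$ in $\QCoh(B\CG)$ is
$$\Tot\on{Hom}_k(A,A^{\otimes\bullet})\simeq|A\otimes R^{\otimes\bullet}|^*\simeq(A\otimes_Rk)^*.$$

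\sssec{}
Let $A_m$ and $R_m$ be the subalgebras on the first $m$ variables. Since $\partial/\partial x$ is surjective on $k[x]$, we have $\on{Tor}_j^{R_m}(A_m,k)=0$ for $j\ne m$. Passing to the colimit over $m$ gives $A\otimes_Rk=0$.

For any $F\in\QCoh(B\CG)$, the object $A\otimes F=f_*f^*F$ is a direct sum of shifts of $A$. So no object of the ideal generated by $A$ has a non-zero map to $\CO$, and this ideal is proper. By Lemma \ref{l:null}(a) and Theorem \ref{t:crit}, $\bLoc_{B\CG}$ is not fully faithful. \qed

\end{document}
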